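\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fR}{\mathfrak R}
\newcommand{\sL}{\mathsf L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\vac}{|0\rangle}
\newcommand{\cav}{\langle 0|}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}

\title{Isomonodromic deformations of arbitrary Fuchsian systems\\ and $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
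\maketitle

\begin{abstract}
We express the solution and the isomonodromic tau function of an arbitrary Fuchsian system through conformal blocks of a $W$-algebra. In rank $N$ this is the $W_N$-algebra with $c=N-1$, and every other simple Lie algebra is covered as well. No condition is imposed on spectral types, resonances or Jordan blocks. Each conformal block extends holomorphically to the universal cover of the configuration space, and the Fourier series for the tau function converges absolutely on the whole cover. We also prove that the $W_N$ vertex operators attached to 3-point systems span, up to any given level, the space of all vertex operators.
\end{abstract}

\section{Introduction}

The tau functions of many isomonodromic problems are Fourier series whose coefficients are conformal blocks. The first such formula \cite{GamIL} expresses the Painlev\'e VI tau function through $c=1$ Virasoro blocks. It was proved in \cite{BSh,ILT}, and the latter paper treats rank 2 Fuchsian systems with any number of poles and generic monodromy. The underlying idea, that a tau function is a correlator of fields which create monodromy, is due to Sato, Miwa and Jimbo \cite{SMJ}.

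In rank $N$ the Virasoro algebra is replaced by the $W_N$-algebra with $c=N-1$. For $N\ge3$ the Ward identities leave infinitely many matrix elements of a vertex operator undetermined \cite{BW}, and an arbitrary choice of them may lead to divergent series. Gavrylenko, Iorgov and Lisovyy \cite{GIL} avoided this difficulty by considering semi-degenerate systems, in which all poles but two have spectral type $(N-1,1)$. Their main theorem gives the solution and the tau function of such a system, provided that the monodromy along each circle of a pants decomposition has distinct eigenvalues. Explicit series for this case were obtained in \cite{GILb}.

For other spectral types, Gavrylenko \cite{Gav} conjectured the same expansion, with vertex operators labelled by the monodromy of 3-point systems. Gavrylenko and Marshakov \cite{GM} built such operators from free fermions and derived the formula by formal operator calculus. A matching Fredholm determinant representation was proved in \cite{GL,CGL}. These works concern the general linear group and generic monodromy, and they require the auxiliary 3-point problems to be solvable. For other groups, there is a Pfaffian formula for orthogonal 4-point systems \cite{BDH}, and a relation between Fuchsian systems and simply laced $W$-algebras was proposed in \cite{BER}.

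The aim of this paper is to prove the correspondence for all Fuchsian systems. Let the residues lie in a simple Lie algebra $\g$ with root lattice $\fR$. If $\g$ is simply laced and the monodromies along the cutting circles are diagonalizable, the result reads
\begin{equation}\label{claim}
\tau(z)=\sum_{w_1,\ldots,w_{n-3}\in\fR}e^{\sum_k(\beta_k,w_k)}
\langle-\theta_{n-1}|V_{n-2}(z_{n-2})\cP_{\sigma_{n-3}+w_{n-3}}\cdots\cP_{\sigma_1+w_1}V_1(z_1)|\theta_0\rangle .
\end{equation}
Here $V_k$ is a primary vertex operator of the $W$-algebra with $c=\operatorname{rank}\g$, determined by the monodromy of the $k$-th pair of pants. The projector $\cP_\sigma$ selects the Fock module of weight $\sigma$, and the $\beta_k$ are twist parameters. The general statement is given by Theorems \ref{main} and \ref{fourier}. It goes beyond the works above in three respects.
\begin{itemize}
\item The monodromy is arbitrary. It may be reducible, resonant or non-diagonalizable, and the 3-point problems may have no solution. Jordan blocks along the cutting circles produce logarithmic conformal blocks.
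\item The Lie algebra is arbitrary, including the exceptional ones.
\item The formula is global. Every block extends holomorphically to the universal cover of the configuration space, and the Fourier series converges absolutely there. Its sum vanishes exactly where the Riemann--Hilbert problem has no solution.
\end{itemize}

Two results on conformal blocks are obtained along the way. First, the isomonodromic $W_N$ vertex operators are complete, and the minimal set of matrix elements found in \cite{BW,GIL} satisfies no further relation (Theorem \ref{complete}). This addresses the expectation \cite{Gav,GIL} that monodromy data label a basis of vertex operators. Second, the $c=1$ Virasoro blocks and the semi-degenerate $W_N$ blocks with non-resonant intermediate weights continue analytically to all configurations of distinct points (Corollary \ref{corblocks}). For comparison, the convergence theorem of \cite{LF} for general quivers gives a positive radius and excludes $c=N-1$. The Virasoro blocks of Liouville theory are treated in \cite{BGKRX}.

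Our method is to write the vertex operator as a product of two loop group elements acting in the basic representation, and several of its ingredients are borrowed. The twisting of fields by a connection extends Li's $\Delta$-operator \cite{Li}; see \cite{Iw} for a recent general theory of such twists. The action of complex loops on analytic vectors is in the spirit of Goodman and Wallach \cite{GW}. Matrix coefficients of loops were related to Widom constants in \cite{CW}, and the decomposition of the Riemann--Hilbert problem into pants follows \cite{GL,CGL}.

The paper is organized as follows. Section \ref{sec2} describes monodromy data and their decomposition into pants. Section \ref{sec3} attaches a representation of the $W$-algebra to each local connection. Section \ref{sec4} constructs the vertex operators and proves their completeness. The solution and the tau function are obtained in Section \ref{sec5}. The analytic estimates are collected in the appendix.

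\section{Fuchsian systems}\label{sec2}

\subsection{Generalities}

Let $G$ be a simply connected simple complex Lie group, written as a matrix group, with Lie algebra $\g$ and Cartan subalgebra $\h$. The invariant form $(\cdot,\cdot)$ is normalized so that long roots have square $2$, and it identifies $\h^*$ with $\h$. For $G=SL_N$ it is the trace form. The coroot lattice $\fR^\vee$ lies in the root lattice $\fR$ and equals it when $\g$ is simply laced. We write $E_\alpha$ for root vectors and put $\Delta_\theta=\frac12(\theta,\theta)$.

Let $n\ge3$ and $m=n-2$. We consider the system
\begin{equation}\label{FS}
\partial_y\Phi=A(y)\Phi,\qquad A(y)=\sum_{k=0}^{m}\frac{A_k}{y-z_k},\qquad A_k\in\g,
\end{equation}
with singular points $z_0=0,z_1,\ldots,z_m$ and $z_{m+1}=\infty$. For $SL_N$ this is the transpose of the system in \cite{GIL}. The substitution $\Phi\mapsto g\Phi$ replaces $A$ by ${}^gA=gAg^{-1}+\partial g\,g^{-1}$.

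\begin{defn}
A normal form is a pair $S=(\sigma,\nu)$ with $\sigma\in\h$ and $\nu=\sum c_\alpha E_\alpha$, where the roots that occur are positive for some ordering and satisfy $(\alpha,\sigma)\in\mathbb Z$. We put
\[
\Phi_S(y)=y^\sigma y^\nu,\qquad \nu(y)=y^\sigma\nu y^{-\sigma},\qquad
A_S(y)=\partial\Phi_S\,\Phi_S^{-1}=\frac{\sigma+\nu(y)}{y}.
\]
\end{defn}

The function $\nu(y)$ is a Laurent polynomial, and the monodromy of $\Phi_S$ is $e^{2\pi i\sigma}e^{2\pi i\nu}$. By the Jordan decomposition, every element of $G$ is conjugate to such a monodromy. We use two classical theorems.
\begin{itemize}
\item \emph{Levelt form} \cite{BV}. A connection with a simple pole at $0$ is holomorphically gauge equivalent to some $A_S$ with $\nu(y)$ polynomial. Here $\sigma$ is conjugate to the semisimple part of the residue.
\item \emph{Birkhoff--Grothendieck theorem} \cite{Gr}. A holomorphic $G$-bundle on $\mathbb P^1$ has frames over $\C$ and over $\mathbb P^1\setminus\{0\}$ that are related by $y^\lambda$ with $\lambda\in\fR^\vee$. It is trivial if and only if $\lambda=0$.
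\end{itemize}
Thus near the singular points
\begin{equation}\label{local}
\Phi(y)=G_k(y)\,\Phi_{\Lambda_k}(y-z_k)\,C_k,\qquad k=0,\ldots,m+1,
\end{equation}
with $G_k$ holomorphic, $C_k\in G$ constant, and $\Lambda_k$ a Levelt form with exponent $\theta_k\in\h$. At infinity $y-z_k$ stands for $1/y$, and we normalize $C_{m+1}=G_{m+1}(\infty)=1$. A change of local coordinate affects only $G_k$.

By \emph{monodromy data} $\mathsf m$ we mean any collection $(\Lambda_k,C_k)$ whose local monodromies satisfy the cyclic relation. Let $\cT$ be the universal cover of the space of configurations $z=(z_1,\ldots,z_m)$ of distinct points of $\C^*$. For each $z\in\cT$ the data define a flat bundle on the punctured sphere, and \eqref{local} extends it to a holomorphic $G$-bundle $E_z$ with a logarithmic connection. The Riemann--Hilbert problem of finding $\Phi$ from $\mathsf m$ is solvable if and only if $E_z$ is trivial. Every system \eqref{FS} arises in this way. Where the problem is solvable, the $A_k$ obey the Schlesinger equations, and the tau function \cite{JMU} is defined up to a constant factor by
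\begin{equation}\label{JMU}
d\log\tau=\frac12\sum_{k=1}^m\res_{y=z_k}(A,A)\,dz_k=\sum_{0\le k<l\le m}(A_k,A_l)\,d\log(z_k-z_l).
\end{equation}

\subsection{Three-point systems and gluing}

\begin{defn}
A pair of pants from $S$ to $S'$ is a triple $(B,\Psi_+,\Psi_-)$ with the following properties. The function $B(y)$ is rational and $\g$-valued, with at most a simple pole at $1$ and no other pole in $\C^*$. The $G$-valued functions $\Psi_+$ and $\Psi_-$ are holomorphic for $0<|y|<1$ and $1<|y|<\infty$, and meromorphic at $0$ and $\infty$, respectively. Finally, ${}^{\Psi_+}B=A_S$ and ${}^{\Psi_-}B=A_{S'}$.
\end{defn}

The basic example is a 3-point Fuchsian system together with its Frobenius series $\Psi_\pm$, which are holomorphic at $0$ and $\infty$. Higher poles of $B$ are allowed in order to cover unsolvable 3-point problems.

Given $\log z$, we move the pole from $1$ to $z$ by setting
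\begin{equation}\label{rescale}
B^z(y)=z^{-1}B(y/z),\qquad \Psi^z_+(y)=D_S\,\Psi_+(y/z),\qquad \Psi^z_-(y)=D_{S'}\,\Psi_-(y/z),
\end{equation}
where $D_S=\Phi_S(y)\Phi_S(y/z)^{-1}=z^{\nu(y)}z^\sigma$ is a Laurent polynomial in $y$. The functions $\Psi^z_\pm$ again transform $B^z$ into $A_S$ and $A_{S'}$.

Let $\cR\subset\cT$ be the domain $|z_1|<\cdots<|z_m|$, with coordinates $\log z_k$. For $z\in\cR$ consider the annuli
\[
N_k=\{|z_k|<|y|<|z_{k+1}|\}\quad(0\le k\le m),\qquad
U_k=\{|z_{k-1}|<|y|<|z_{k+1}|\}\quad(1\le k\le m).
\]
A \emph{chain} consists of normal forms $S_k=(\sigma_k,\nu_k)$, $0\le k\le m$, and pants $(B_k,\Psi_{k,\pm})$ from $S_{k-1}$ to $S_k$. We require $\nu_0(y)$ to be polynomial in $y$ and $\nu_m(y)$ to be polynomial in $1/y$. Take trivial bundles with connections $B_k^{z_k}$ on $U_k$ and $A_{S_k}$ on $N_k$, adding $0$ to $N_0$ and $\infty$ to $N_m$. Gluing them by the $\Psi^{z_k}_{k,\pm}$ gives a bundle on $\mathbb P^1$ with a logarithmic connection. Its exponents at the ends are $\theta_0=\sigma_0$ and $\theta_{m+1}=-\sigma_m$.

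\begin{lem}\label{chain}
The monodromy data of the glued bundle do not depend on $z\in\cR$. All monodromy data come from a chain. For $0<k<m$, one may take for $S_k$ any normal form whose monodromy is conjugate to the monodromy along $N_k$.
\end{lem}

\begin{proof}
Let $\Phi_k$ solve $\partial\Phi_k=B_k\Phi_k$. The horizontal sections in the charts are $\Phi_{S_k}(y)$ and $\Phi_k(y/z_k)$. By \eqref{rescale}, the constant matrices relating them do not depend on $z$. At $z_k$ the rescaling is a change of local coordinate. This proves the first claim.

Conversely, fix $\mathsf m$ and $z\in\cR$. Over $N_k$ the bundle $E_z$ has a frame in which the connection is $A_{S_k}$, since the monodromies agree. For $k=0,m$ we take the frames given by \eqref{local}. Use the frames on $N_{k-1}$ and $N_k$ to attach trivial bundles over $|y|<|z_k|$ and $|y|>|z_k|$ to $E_z|_{U_k}$. The resulting bundle on $\mathbb P^1$ has a frame over $\C$ that is meromorphic at infinity. In this frame the connection is rational. Together with the two transition functions, it defines a pair of pants once \eqref{rescale} is undone.
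\end{proof}

For $0<k<m$, let $\fR_k\subset\fR$ be generated by the roots occurring in $\nu_k$, and put
\[
\mathfrak B_k=\{\beta\in\h:\ e^{(\beta,w)}=1\text{ for all }w\in\fR_k\},\qquad \mathfrak B=\prod_k\mathfrak B_k .
\]
If $\beta_k\in\mathfrak B_k$, then $e^{\beta_k}$ commutes with $A_{S_k}$. Replacing each $\Psi_{k,-}$ by $e^{\beta_k}\Psi_{k,-}$ therefore gives a new chain. Its monodromy data $\mathsf m(\beta)$ are the Fenchel--Nielsen twists of $\mathsf m$. When the monodromy along $N_k$ is diagonalizable, we have $\nu_k=0$, $\fR_k=0$ and $\mathfrak B_k=\h$.

\section{$W$-algebras and their representations}\label{sec3}

\subsection{Definition}

Let $\sL=\bigoplus_{d\ge0}\sL_d$ be the basic representation of the affine algebra
\[
[\xi_{(p)},\eta_{(q)}]=[\xi,\eta]_{(p+q)}+p\,\delta_{p+q,0}(\xi,\eta),\qquad \xi,\eta\in\g .
\]
It is irreducible, integrable and unitary. It is also a vertex operator algebra, with vacuum $\vac$, fields $Y(a,y)$, currents $J_\xi(y)=\sum\xi_{(p)}y^{-p-1}$ and Sugawara field $T(y)=\sum L_py^{-p-2}$. The $\h$-weights $w$ of $\sL_d$ lie in $\fR$ and satisfy $(w,w)\le2d$. We put $\overline\sL=\prod\sL_d$ and $\sL'=\bigoplus\sL_d^*$.

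Our $W$-algebra is the Casimir algebra $\cW=\sL^G$. For simply laced $\g$ it has $c=\operatorname{rank}\g$ and lies in the zero weight space of $\sL$, which is the free boson algebra generated by $J_h$, $h\in\h$; see \cite{BS}. For $G=SL_N$ it is the algebra $W_N$ used in \cite{GIL}, by \cite[Theorem 4.2]{FKRW}. In that case it is generated by
\[
W^{(j)}(y)=\sum_{i_1<\cdots<i_j}:\!J_{h_{i_1}}(y)\cdots J_{h_{i_j}}(y)\!:\;=\sum_pW^{(j)}_py^{-p-j},\qquad j=2,\ldots,N,
\]
where $h_1,\ldots,h_N$ are the weights of $\C^N$.

For $X(y)=\sum X_py^p$ with $X_p\in\g$, put $\hat X=\sum(X_p)_{(p)}$. The assignment $\xi x^p\mapsto\xi_{(p)}$, $p\ge0$, integrates to an action $\rho$ of $G[[x]]$ on $\sL$. The commutator formula of the vertex algebra takes the form
\begin{equation}\label{comm}
[\hat X,Y(a,y)]=Y\bigl(\rho(X(y+x))a,\,y\bigr).
\end{equation}

\subsection{Action of analytic loops}

For $s>0$ let $\cH_s\subset\overline\sL$ be the completion of $\sL$ in the norm $\|s^{-L_0}v\|$. If $s<s'$, the inclusion $\cH_s\subset\cH_{s'}$ is Hilbert--Schmidt, because the character of $\sL$ converges in the unit disc. Products of operators below are compositions along an increasing sequence of radii. The sign $\propto$ denotes equality up to a non-zero scalar.

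\begin{lem}\label{loops}
Let $g$ be a holomorphic map from $U=\{r<|y|<R\}$ to $G$, where $0\le r<R\le\infty$. There is a non-zero operator $\hat g$, unique up to a scalar, which is bounded from $\cH_s$ to $\cH_{s'}$ whenever $r<s<s'<R$ and satisfies
\begin{equation}\label{Jconj}
\hat g\,J_\xi(y)=\bigl[J_{g\xi g^{-1}}(y)+(g^{-1}\partial g,\xi)\bigr]\,\hat g\qquad\text{for } s<|y|<s'.
\end{equation}
It has the following properties.
\begin{enumerate}
\item[(i)] It does not change when $U$ is shrunk, and $\widehat{gg'}\propto\hat g\hat g'$. For $g=e^X$ one can take $\hat g=\sum\hat X^l/l!$, and this series converges in operator norm.
\item[(ii)] If $r=0$ and $g$ is meromorphic at $0$, then $\hat g$ preserves $\sL$, and
\begin{equation}\label{Yconj}
\hat g\,Y(a,y)=Y\bigl(\rho(g(y+x))a,\,y\bigr)\,\hat g
\end{equation}
as Laurent series at $0$. If $g$ is holomorphic at $0$, then $\hat g\propto\rho(g)$, so that $\hat g\vac\propto\vac$. The corresponding statements hold at $\infty$, with $\sL'$ and $\cav$ in place of $\sL$ and $\vac$.
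\item[(iii)] For $\lambda\in\fR^\vee$, the operator $\widehat{y^\lambda}$ shifts $\h$-weights by $-\lambda$.
\end{enumerate}
\end{lem}

The proof is given in Appendix \ref{app}. We write $\hat g^{-1}$ for the multiple of $\widehat{g^{-1}}$ that is inverse to $\hat g$.

\subsection{Representations attached to connections}

Let $A(y)$ be a meromorphic $\g$-valued germ and let $\partial\Phi=A\Phi$. Put
\[
\Gamma_A(y)=\rho\bigl(\Phi(y+x)\Phi(y)^{-1}\bigr),\qquad Y_A(a,y)=Y\bigl(\Gamma_A(y)a,\,y\bigr),\qquad a\in\cW .
\]
The component of $\Gamma_A$ that lowers the degree by $l$ is a differential polynomial in $A$ of weight $l$, where $\partial^iA$ has weight $i+1$. Since $a$ is $G$-invariant, we also have $\Gamma_A(y)a=\rho(\Phi(y+x))a$.

We say that a vector has \emph{highest weight} $\theta\in\h$ if the positive modes of $\cW$ annihilate it and the zero modes act on it as they act on $\vac$ through $Y_{\theta/y}$. For $W^{(j)}_0$ this eigenvalue is the elementary symmetric polynomial $e_j(\theta)$.

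\begin{prop}\label{modules}
\begin{enumerate}
\item[(a)] For a germ $A$ at $0$, the fields $Y_A$ make $\sL$ a $\cW$-module $\sL^A$. Its Virasoro field is
\begin{equation}\label{TA}
T_A(y)=T(y)+J_{A(y)}(y)+\tfrac12\bigl(A(y),A(y)\bigr).
\end{equation}
\item[(b)] If $A$ and $g$ are meromorphic at $0$, or at $\infty$, then $\hat g\,Y_A(a,y)=Y_{{}^gA}(a,y)\,\hat g$.
\item[(c)] Suppose that $yA(y)$ is regular at $0$, and that the semisimple part of its value there is conjugate to $\theta$. Then $\vac$ has highest weight $\theta$. The same holds for $\cav$ at $\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The fields $Y_A(a,y)$ are mutually local, being combinations of fields of $\sL$ with coefficients in $\C((y))$. Apply \eqref{Yconj} to the loop $x\mapsto\Phi(y+x)\Phi(y)^{-1}$. By the $G$-invariance of $a$ this gives
\[
\Gamma_A(y)Y(a,x)=Y\bigl(\Gamma_A(y+x)a,x\bigr)\Gamma_A(y).
\]
Hence, as in \cite{Li}, the operator product expansion of $Y_A(a,y+x)Y_A(b,y)$ is
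\[
Y\bigl(Y(\Gamma_A(y+x)a,x)\Gamma_A(y)b,\,y\bigr)=Y_A\bigl(Y(a,x)b,\,y\bigr).
\]
Formula \eqref{TA} follows from $\xi_{(1)}L_{-2}\vac=\xi_{(-1)}\vac$ and $\xi_{(2)}L_{-2}\vac=0$.

(b) Combine \eqref{Yconj} with $\rho(g(y+x))\Gamma_A(y)a=\Gamma_{{}^gA}(y)a$.

(c) Let $a$ have degree $d$. The component of $\Gamma_A(y)a$ in $\sL_e$ is $O(y^{e-d})$, and $Y(b,y)\vac$ is regular at $0$ for all $b$. So only $e=0$ contributes to the order $y^{-d}$ of $Y_A(a,y)\vac$. Its coefficient is a $G$-invariant polynomial in the residue of $A$, and thus depends only on $\theta$. At infinity use $\cav Y(b,y)=O(y^{-e-1})$ for $b\in\sL_e$ with $e>0$.
\end{proof}

For a normal form $S$ write $\sL^S=\sL^{A_S}$. By \eqref{TA}, its Virasoro zero mode is
\[
L_0^S=\bigl(L_0+\sigma_{(0)}+\Delta_\sigma\bigr)+\widehat{\nu(y)} .
\]
The first term is diagonal with finite-dimensional eigenspaces, because $(w,w)\le2d$. The second term commutes with it and raises weights, so it is locally nilpotent. Therefore $z^{L_0^S}$ is well defined, and
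\begin{equation}\label{zL}
z^{L_0^S}=z^{\Delta_\sigma}\,z^{\widehat{\nu(y)}}\,z^{\sigma_{(0)}}\,z^{L_0}\propto\hat D_S\,z^{L_0}.
\end{equation}

For $\beta\in\mathfrak B_k$, the operator $e^{\beta_{(0)}}$ commutes with the action of $\cW$ on $\sL^{S_k}$, by part (b). This module thus splits into sectors labelled by the classes $w\in\fR/\fR_k$ of $\h$-weights. We denote the projectors by $\cP_{\sigma_k+w}$. If $\g$ is simply laced and $\nu_k=0$, then $\Gamma$ only adds $(h,\sigma_k)/y$ to $J_h(y)$, and the sector $w$ is the Fock module of highest weight $\sigma_k+w$. If $\nu_k\ne0$, then $L_0^{S_k}$ has Jordan blocks and the module is logarithmic.

\section{Vertex operators and their properties}\label{sec4}

\subsection{Construction}

Let $M_0,M_1,M_\infty$ be $\cW$-modules. A linear map $\mathcal V:M_1\otimes M_0\to\overline{M_\infty}$ is an \emph{intertwiner} if, for all $a\in\cW$, $u\in M_\infty'$, $b\in M_1$ and $v\in M_0$, the series
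\begin{equation}\label{three}
\langle u|Y(a,y)\mathcal V(b)|v\rangle,\qquad
\langle u|\mathcal V\bigl(Y(a,y-1)b\bigr)|v\rangle,\qquad
\langle u|\mathcal V(b)Y(a,y)|v\rangle
\end{equation}
are the expansions at $\infty$, $1$ and $0$ of one rational function with no other poles. Taking residues gives the usual Ward identities. If $b$ has highest weight $\theta$, then $V=\mathcal V(b)$ defines the \emph{primary vertex operator} $V(z)=z^{L_0}Vz^{-L_0-\Delta_\theta}$. Here each $L_0$ is that of the module on which it acts.

\begin{theo}\label{vertex}
Let $(B,\Psi_+,\Psi_-)$ be a pair of pants from $S$ to $S'$. Let $R=\res_{y=1}B$, and let $\theta\in\h$ be conjugate to the semisimple part of $R$. Then
\[
\mathcal V(b)=\hat\Psi_-\,Y(b,1)\,\hat\Psi_+^{-1}
\]
is an intertwiner $\sL^{B(1+x)}\otimes\sL^S\to\overline{\sL^{S'}}$, and $V=\hat\Psi_-\hat\Psi_+^{-1}$ is primary of weight $\theta$. For $s<|z|<s'$, the operator $V(z):\cH_s\to\cH_{s'}$ is Hilbert--Schmidt and holomorphic in $\log z$. With one and the same scalar $c(z)\neq0$,
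\begin{align}
V(z)&=c(z)\,\hat\Psi_-^z\,(\hat\Psi_+^z)^{-1},\label{Vz}\\
\partial_zV(z)&=c(z)\,\hat\Psi_-^z\Bigl[J_R(z)+\tfrac12\res_{y=z}(B^z,B^z)\Bigr](\hat\Psi_+^z)^{-1}.\label{dVz}
\end{align}
\end{theo}

\begin{proof}
By Lemma \ref{loops}(ii), $\langle u'|=\langle u|\hat\Psi_-$ lies in $\sL'$ and $|v'\rangle=\hat\Psi_+^{-1}|v\rangle$ lies in $\sL$. By Proposition \ref{modules}(b), the series \eqref{three} become
\[
\langle u'|Y(\tilde a,y)Y(b,1)|v'\rangle,\qquad
\langle u'|Y\bigl(Y(\tilde a,y-1)b,1\bigr)|v'\rangle,\qquad
\langle u'|Y(b,1)Y(\tilde a,y)|v'\rangle,
\]
where $\tilde a=\Gamma_B(y)a$. This is a finite combination of vectors of $\sL$ whose coefficients are rational functions with poles only at $0,1,\infty$. The intertwining property thus follows from locality and associativity in $\sL$. Taking $b=\vac$ and using Proposition \ref{modules}(c), we see that $V$ is primary of weight $\theta$.

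Since $z^{L_0}\hat gz^{-L_0}\propto\widehat{g(y/z)}$, formula \eqref{Vz} follows from \eqref{rescale} and \eqref{zL}. By Lemma \ref{loops}, $V(z)$ is bounded for all $s<|z|<s'$. It is Hilbert--Schmidt because it factors through an inclusion $\cH_{s''}\subset\cH_{s'}$ with $|z|<s''<s'$. By \eqref{zL} and Lemma \ref{loops}(i), its norm is locally bounded in $\log z$. Its matrix elements are holomorphic, and hence so is the operator.

Now take $a=L_{-2}\vac$ and $b=\vac$ in \eqref{three}, multiply by $y$, and apply the residue theorem. This gives
\[
\partial_zV(z)\big|_{z=1}=L_0^{S'}V-VL_0^S-\Delta_\theta V=\mathcal V(b'),\qquad b'=\res_{x=0}T_{B(1+x)}(x)\vac .
\]
By \eqref{TA}, $b'=R_{(-1)}\vac+\frac12\res_{y=1}(B,B)\vac$. This is \eqref{dVz} at $z=1$. The general case follows by rescaling, since $z^{L_0}J_R(1)z^{-L_0}=zJ_R(z)$.
\end{proof}

We record three properties of this operator.
\begin{itemize}
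\item Up to a scalar, $V$ depends only on the monodromy data of the pants. Indeed, two pairs of pants with the same data are related by $(B,\Psi_\pm)\mapsto({}^\gamma B,\Psi_\pm\gamma^{-1})$ with $\gamma$ holomorphic on $\C^*$, and $\hat\gamma$ cancels in $V$.
\item Let $\nu=\nu'=0$ and $w,w'\in\fR^\vee$. Then $(B,y^w\Psi_+,y^{w'}\Psi_-)$ is a pair of pants with the same monodromy and exponents $\sigma+w$, $\sigma'+w'$. Its vertex operator is $\widehat{y^{w'}}\,V\,\widehat{y^{w}}{}^{-1}$. By Lemma \ref{loops}(iii), its component between the zero sectors is identified with $\cP_{\sigma'+w'}V\cP_{\sigma+w}$.
\item If $\Psi_\pm$ are holomorphic at $0$ and $\infty$, we may normalize $\cav V\vac=1$. Each matrix element of $V$ is then a polynomial in finitely many coefficients of the Frobenius series.
\end{itemize}

\subsection{Completeness}

In this subsection $G=SL_N$. Fix arbitrary $\sigma,\theta,\sigma'\in\h$. Let $W_{-\mu}$ run over the ordered monomials in the modes $W^{(j)}_{-p}$ with $3\le j\le N$ and $1\le p\le j-2$. By \cite[Theorem 3.1]{GIL}, every matrix element of an intertwiner between highest weight modules with these three weights is a linear combination of the elements
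\begin{equation}\label{minimal}
\langle\sigma'|V\,W_{-\mu}|\sigma\rangle ,
\end{equation}
with coefficients that depend only on the weights.

Let $\mathcal X$ be the set of systems $B=R_0/y+R_1/(y-1)$ such that $R_0$, $R_1$ and $R_0+R_1$ have spectra $\sigma$, $\theta$ and $\sigma'$. With its Frobenius series, each $B\in\mathcal X$ is a pair of pants. By Theorem \ref{vertex} and Proposition \ref{modules}(c), it defines an intertwiner of Verma modules with these weights, which we call \emph{isomonodromic}. Its elements \eqref{minimal} are
\[
f_\mu(B)=\cav W_{-\mu}\vac,\qquad\text{computed in the module }\sL^B .
\]

\begin{theo}\label{complete}
For all $\sigma,\theta,\sigma'$, the functions $f_\mu$ are linearly independent on $\mathcal X$. Consequently the elements \eqref{minimal} obey no linear relation valid for all intertwiners. Moreover, every $W_N$ intertwiner at $c=N-1$ between Verma modules agrees, up to any prescribed level, with a finite linear combination of isomonodromic ones.
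\end{theo}

\begin{proof}
Let $P_j$ be the invariant polynomial on $\g$ that restricts to $e_j$ on $\h$. The field $Y_B(W^{(j)},y)$ is polynomial in $(R_0,R_1)$ of degree at most $j$. Its part of degree $j$ comes from the terms of $\Gamma_B$ that have weight $j$ and contain no derivatives. These terms give the vector $\frac1{j!}\bigl(B(y)_{(1)}\bigr)^jW^{(j)}\in\sL_0$. This is an invariant polynomial in $B(y)$ times the vacuum, and restriction to $\h$ shows that the polynomial is $P_j$. Write
\[
P_j(R_0+uR_1)=\sum_{p\ge0}Q_{j,p}\,y^p,\qquad u=\frac y{y-1}.
\]
Since $yB(y)=R_0+uR_1$, the top degree part of $f_\mu$ is the monomial $Q_\mu$ obtained from $W_{-\mu}$ by the substitution $W^{(j)}_{-p}\mapsto Q_{j,p}$.

Consider the map $\kappa$ on $\g\times\g$ with components
\[
P_j(R_0),\quad P_j(R_1),\quad P_j(R_0+R_1),\quad Q_{j,1},\ldots,Q_{j,j-2},\qquad j=2,\ldots,N.
\]
A polynomial in $u$ of degree at most $j$ is determined by its $(j-2)$-jet at $0$, its value at $1$ and its coefficient of $u^j$. So the components of $\kappa$ are related by an invertible linear map to the coefficients of the polynomials $P_j(R_0+uR_1)$. By the theorem of Charbonnel and Moreau \cite[Theorem 1]{CM}, the common zero set of these coefficients has codimension equal to their number. By homogeneity and upper semicontinuity of fibre dimension, every non-empty fibre of $\kappa$ has this codimension. Hence $\kappa$ is open. Its image contains a neighbourhood of $0$ and is stable under scaling, so $\kappa$ is surjective.

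Suppose that a non-trivial combination $F=\sum c_\mu f_\mu$ vanishes on $\mathcal X$. The $Q_{j,p}$ with $1\le p\le j-2$ are algebraically independent, so the top degree part of $F$ is $\phi(Q)$ for a non-zero polynomial $\phi$. Choose $Q^*$ with $\phi(Q^*)\ne0$, and choose $R^*\in\g\times\g$ with $\kappa(R^*)=(0,0,0,Q^*)$. Since $\kappa$ is open, there are points $R^\epsilon\to R^*$, as $\epsilon\to0$, with
\[
\kappa(R^\epsilon)=\bigl(\epsilon^jP_j(\sigma),\ \epsilon^jP_j(\theta),\ \epsilon^jP_j(\sigma'),\ Q^*\bigr).
\]
Then $R^\epsilon/\epsilon\in\mathcal X$, and $0=\epsilon^{\deg F}F(R^\epsilon/\epsilon)\to\phi(Q^*)$. This contradiction proves the linear independence.

Finally, the matrix elements up to a given level involve only a finite set $I$ of indices $\mu$. The vectors $(f_\mu(B))_{\mu\in I}$ with $B\in\mathcal X$ span $\C^I$, which gives the last claim.
\end{proof}

\section{Solution of the Fuchsian system and the tau function}\label{sec5}

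Let $\mathsf m$ be arbitrary monodromy data. Choose a chain for $\mathsf m$ by Lemma \ref{chain}, and let $V_1,\ldots,V_m$ be the vertex operators of its pants. By Proposition \ref{modules}(c), we may write $\vac=|\theta_0\rangle$ in $\sL^{S_0}$, and $\cav=\langle-\theta_{m+1}|$ in the dual of $\sL^{S_m}$. Put
\[
|\Theta\rangle=V_m(z_m)\cdots V_1(z_1)\vac,\qquad \cZ(z)=\langle0|\Theta\rangle .
\]

For $G=SL_N$ we also need the degenerate fields. Let $\psi(v,y)$, $v\in\C^N$, be the field from $\sL$ to the level one module with top component $\C^N$. It satisfies $[\xi_{(p)},\psi(v,y)]=y^p\psi(\xi v,y)$ and $\psi(v,y)\vac=v+O(y)$. Let $\psi_j(y)$ be its value on the $j$-th column of $\Phi_{S_m}(y)$, and let $\langle h_i|$ be the $i$-th coordinate on the top component. For $\nu_m=0$, the field $\psi_j$ is the exponential of charge $h_j$ used in \cite{GIL}, up to normalization.

\begin{theo}\label{main}
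For $z\in\cR$, the sums over intermediate states in $\cZ$ converge absolutely, and $\cZ$ is holomorphic on $\cR$. The Riemann--Hilbert problem is solvable if and only if $\cZ(z)\ne0$, and there $\cZ$ is its tau function. Write the solution for $|y|>|z_m|$ as $\Phi=K^{-1}\Phi_{S_m}$ with $K(\infty)=1$. Then
\begin{equation}\label{solG}
(\partial_yK\,K^{-1},\xi)=-\frac{\cav J_\xi(y)|\Theta\rangle}{\langle0|\Theta\rangle},\qquad \xi\in\g,
\end{equation}
and for $G=SL_N$
\begin{equation}\label{solN}
\Phi_{ij}(y)=\frac{\langle h_i|\psi_j(y)|\Theta\rangle}{\langle0|\Theta\rangle}.
\end{equation}
\end{theo}

\begin{proof}
Choose radii $|z_k|<s_k<|z_{k+1}|$. By Theorem \ref{vertex}, the operators $V_k(z_k):\cH_{s_{k-1}}\to\cH_{s_k}$ are Hilbert--Schmidt and holomorphic. A homogeneous orthonormal basis of $\sL$ is orthogonal in every $\cH_s$, and a Hilbert--Schmidt matrix remains Hilbert--Schmidt when its entries are replaced by their moduli. This proves the first claim.

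Fix $z$, and drop the superscripts $z_k$ on $B_k$ and $\Psi_{k,\pm}$. Choose a Birkhoff--Grothendieck frame of $E_z$ over $\C$, and let $A$ be the connection in this frame. Comparing the frame with the charts gives holomorphic maps $H_k:U_k\to G$ and $K_k:N_k\to G$ such that
\[
{}^{H_k}A=B_k,\qquad K_{k-1}=\Psi_{k,+}H_k,\qquad K_k=\Psi_{k,-}H_k .
\]
Here $K_0$ is holomorphic at $0$, and $K_m=Ky^\lambda$ with $K$ holomorphic at $\infty$. By Lemma \ref{loops}(i), the same operator $\hat H_k$ serves on $N_{k-1}$ and on $N_k$. So \eqref{Vz} gives
\begin{equation}\label{key}
V_k(z_k)\propto\bigl(\hat K_k\hat H_k^{-1}\bigr)\bigl(\hat H_k\hat K_{k-1}^{-1}\bigr)=\hat K_k\hat K_{k-1}^{-1}.
\end{equation}
The product over $k$ telescopes, and $\hat K_0^{-1}\vac\propto\vac$. Hence
\[
|\Theta\rangle\propto\hat K\,\widehat{y^\lambda}\,\vac,\qquad \cZ\propto\cav\widehat{y^\lambda}\vac .
\]
By Lemma \ref{loops}(iii), $\cZ\ne0$ if and only if $\lambda=0$, that is, if and only if $E_z$ is trivial.

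Let $\lambda=0$, and normalize the frame by $K(\infty)=1$. Then $A$ is the Fuchsian system \eqref{FS}, and $\Phi=K^{-1}\Phi_{S_m}$. Fix $k$, and put $H=H_k$ and $R=\res_{y=z_k}B_k$. In the product defining $\partial_{z_k}\cZ$, use \eqref{dVz} for the $k$-th factor and \eqref{key} for the others. The scalars are the same as in $\cZ$, so
\begin{align*}
\partial_{z_k}\log\cZ&=\cav\hat H^{-1}J_R(z_k)\hat H\vac+\tfrac12\res_{y=z_k}(B_k,B_k)\\
&=-\bigl(\partial H\,H^{-1},R\bigr)\big|_{y=z_k}+\tfrac12\res_{y=z_k}(B_k,B_k),
\end{align*}
where we used \eqref{Jconj} and $\cav J_\xi(y)\vac=0$. On the other hand, $HAH^{-1}=B_k-\partial H\,H^{-1}$, and $H$ is holomorphic at $z_k$. The last expression therefore equals $\frac12\res_{y=z_k}(A,A)$. This is \eqref{JMU}.

Near infinity write $K=e^X$ with $X=O(y^{-1})$. Then $\cav e^{\hat X}=\cav$, so that $|\Theta\rangle=\cZ\,e^{\hat X}\vac$. Formula \eqref{solG} now follows from \eqref{Jconj}. Similarly, $\langle h_i|e^{\hat X}=\langle h_i|$ and $e^{-\hat X}\psi(v,y)e^{\hat X}=\psi(K(y)^{-1}v,y)$, which gives \eqref{solN}.
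\end{proof}

For $w=(w_1,\ldots,w_{m-1})\in\prod_k\fR/\fR_k$, define the conformal block
\[
\mathcal F_w(z)=\langle-\theta_{m+1}|V_m(z_m)\,\cP_{\sigma_{m-1}+w_{m-1}}V_{m-1}(z_{m-1})\cdots\cP_{\sigma_1+w_1}V_1(z_1)|\theta_0\rangle .
\]

\begin{theo}\label{fourier}
Every block $\mathcal F_w$ extends holomorphically from $\cR$ to $\cT$. The series
\begin{equation}\label{tau}
\tau(z,\beta)=\sum_{w}e^{(\beta_1,w_1)+\cdots+(\beta_{m-1},w_{m-1})}\,\mathcal F_w(z)
\end{equation}
converges absolutely and locally uniformly on $\cT\times\mathfrak B$. Its sum vanishes exactly where the Riemann--Hilbert problem with data $\mathsf m(\beta)$ has no solution. Elsewhere it is the tau function of that problem.
\end{theo}

\begin{proof}
The twist replaces $V_k(z_k)$ by $e^{(\beta_k)_{(0)}}V_k(z_k)$. By Lemma \ref{loops}(i), the resulting function $\cZ(z,\beta)$ is holomorphic on $\cR\times\mathfrak B$. Theorem \ref{main} then proves the statement for $z\in\cR$.

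Next we fix $\beta$ and continue $\cZ$ to $\cT$. For $SL_N$ this is the theorem of Miwa \cite{Miwa}; the following argument works for every $G$. Given $z^*\in\cT$, choose a M\"obius map $y\mapsto(ay+b)/(cy+d)$ that sends all $n$ singular points to points of $\C^*$ with distinct moduli. Add the new $0$ and $\infty$ as singular points with trivial local data, which does not change the bundle. After relabelling, Theorem \ref{main} applies to this $(n+2)$-point problem for $z$ in a connected neighbourhood $O$ of $z^*$. Since the residues sum to zero, the M\"obius map adds
\[
\sum_{k=1}^m(A_k,A_k)\,d\log(cz_k+d)
\]
to the form \eqref{JMU}, and the coefficients $(A_k,A_k)=2\Delta_{\theta_k}$ are constant. Dividing by $\prod_k(cz_k+d)^{2\Delta_{\theta_k}}$, we get a holomorphic function $\tau_O$ on $O$. It vanishes exactly where $E_z$ is non-trivial and satisfies \eqref{JMU} elsewhere.

If one of the $\tau_O$ vanishes identically, then all of them do, as does $\cZ$, because $\cT$ is connected. Otherwise any two of these functions have a locally constant non-zero ratio on their common domain. Since $\cT$ is simply connected, they can be rescaled so as to glue to a holomorphic extension of $\cZ(\cdot,\beta)$.

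We now use Hartogs' lemma \cite[\S2.2]{Hor}. Let $D'\subset D$ be concentric polydiscs. If a function is holomorphic on $D'\times\Omega$ and extends holomorphically to $D$ for each fixed point of $\Omega$, then it is holomorphic on $D\times\Omega$. Thus the set of $z$ near which $\cZ$ is jointly holomorphic for all $\beta$ is open and closed in $\cT$. It contains $\cR$, so it is all of $\cT$.

Finally, $\cZ$ depends on $\beta$ only through the character $w\mapsto e^{\sum(\beta_k,w_k)}$ of $\prod\fR/\fR_k$. These characters form a finite union of complex tori. The Laurent expansion of $\cZ$ over this group converges absolutely and locally uniformly, and its coefficients are holomorphic on $\cT$. On $\cR$ these coefficients are the $\mathcal F_w$.
\end{proof}

For simply laced $\g$ and $\nu_1=\cdots=\nu_{m-1}=0$, formula \eqref{tau} is \eqref{claim}. By the second property after Theorem \ref{vertex}, $\mathcal F_w$ is then proportional to the block $\mathcal F_0$ of the pants with the same monodromy and exponents $\sigma_k+w_k$. This is the form conjectured in \cite{Gav}.

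Semi-degenerate vertex operators, of weight $ah_1$, are unique up to a scalar \cite[Proposition 3.2]{GIL}. For generic semi-degenerate monodromy, \eqref{solN} and \eqref{tau} therefore reduce to Theorem 5.1 and Proposition 5.3 of \cite{GIL}, up to the normalization of the vertex operators. The same uniqueness gives a statement about ordinary conformal blocks.

\begin{cor}\label{corblocks}
Let $c=N-1$ and $n\ge4$. Consider the $n$-point $W_N$ block in the linear channel, with arbitrary weights at $0$ and $\infty$ and weights $a_kh_1$ at the points $z_k$. Assume that $(\alpha,\sigma_k)\notin\mathbb Z$ for all roots $\alpha$ and all intermediate weights $\sigma_k$. If $N\ge3$, assume also that $a_k\notin\mathbb Z$. Then the series defining the block converges for $|z_1|<\cdots<|z_m|$, and its sum extends holomorphically to $\cT$.
\end{cor}

\begin{proof}
A perturbation of rank at most one of a matrix with simple spectrum can have any characteristic polynomial. So for each $k$ there is a 3-point Fuchsian system with exponents $\sigma_{k-1},a_kh_1,\sigma_k$, whose residue at $1$ is a scalar plus a matrix of rank at most one. These systems and their Frobenius series form a chain with $\nu_k=0$ for $0<k<m$ and $\cav V_k\vac\ne0$. The Fock modules of weights $\sigma_k$ are irreducible Verma modules \cite{FKRW}. The vertex operators are unique up to scalars, by the Virasoro Ward identities for $N=2$ and by \cite[Proposition 3.2]{GIL} for $N\ge3$. So $\mathcal F_0$ is a non-zero multiple of the given block, and Theorems \ref{main} and \ref{fourier} apply.
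\end{proof}

As an example, take $n=4$, $z_1=t$ and $z_2=1$. Let $S_1=(\sigma,\nu)$ with $[\sigma,\nu]=0$ and $|\Re(\alpha,\sigma)|<1$ for all roots, and put $\Sigma=\sigma+\nu$. Suppose that both pants are Fuchsian, with
\[
B_1=\frac{\Sigma-R}{y}+\frac{R}{y-1},\qquad B_2=\frac{\Sigma}{y}+\frac{R'}{y-1}.
\]
The Frobenius series begin as
\[
\Psi_{1,-}=1+y^{-1}(1+\ad\Sigma)^{-1}R+\cdots,\qquad \Psi_{2,+}=1+y\,(1-\ad\Sigma)^{-1}R'+\cdots .
\]
Keeping the intermediate states of degree at most one, we obtain
\[
\tau(t)=t^{\Delta_\sigma-\Delta_{\theta_0}-\Delta_{\theta_1}}\left[1-\Bigl(R',\ \frac{t^{1+\ad\Sigma}}{(1+\ad\Sigma)^2}\,R\Bigr)+\cdots\right].
\]
This extends Jimbo's asymptotic formula \cite{Jimbo} to every simple $\g$. For $\nu\ne0$ the operator $t^{\ad\Sigma}$ produces the logarithmic terms.

\section{Discussion}

Three questions remain open here. First, we have used only the linear channel, as in \cite{GIL}. For $n\ge6$ there are other pants decompositions. Theorem \ref{vertex} provides the intertwiners they require, but we have not estimated the corresponding sums.

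Second, the matrix elements of $V$ are computed from a 3-point system, not directly from its monodromy. In the semi-degenerate case the structure constants are products of Barnes functions \cite{GIL}. We do not obtain a product formula for non-rigid pants.

Third, we have proved completeness only for $W_N$, where the generators and the reduction to \eqref{minimal} are explicit. The theorem of \cite{CM} holds for every simple Lie algebra, which suggests that Theorem \ref{complete} extends to types $D$ and $E$.

\appendix
\section{Proof of Lemma \ref{loops}}\label{app}

\emph{Estimates.} Let $\xi\in\g$ be Hermitian with $(\xi,\xi)=1$. Then
\[
\tfrac12\xi_{(0)}^2+\sum_{p>0}\xi_{(-p)}\xi_{(p)}\le L_0,
\]
because the difference is the zero mode of a unitary coset Virasoro algebra. Together with the commutation relations, this gives $\|\xi_{(p)}v\|\le C|\xi|\sqrt{d+|p|}\,\|v\|$ for all $\xi\in\g$ and $v\in\sL_d$. For $s<s'$ and $\delta=\log(s'/s)$ we have $\sup_d(1+d)e^{-2d\delta}\le1+1/\delta$. Hence
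\[
\|\xi_{(p)}\|_{\cH_s\to\cH_{s'}}\le C|\xi|\,(s')^p\sqrt{(1+|p|)(1+1/\delta)} .
\]
In particular, $J_\xi(y):\cH_s\to\cH_{s'}$ is bounded for $s<|y|<s'$. To see this for the modes $p\ge0$, first decrease $s'$ below $|y|$.

Let $X$ be holomorphic in $U$, and let $s<s'$ lie in a fixed compact subinterval of $(r,R)$. Summing over $p$ gives $\|\hat X\|_{\cH_s\to\cH_{s'}}\le C_X\delta^{-1/2}$. Divide $[\log s,\log s']$ into $l$ equal parts. Then
\[
\|\hat X^l\|_{\cH_s\to\cH_{s'}}\le\bigl(C_X\sqrt{l/\delta}\,\bigr)^l .
\]
So $e^{\hat X}=\sum\hat X^l/l!$ converges in norm, locally uniformly in $X$, and has inverse $e^{-\hat X}$.

\emph{Existence.} Taking Laurent coefficients in $y$, we see that \eqref{Jconj} is equivalent to
\begin{equation}\label{modes}
\hat g\,\hat Z=\Bigl[\widehat{gZg^{-1}}+\oint(g^{-1}\partial g,Z)\,\frac{dy}{2\pi i}\Bigr]\hat g
\end{equation}
for all Laurent polynomials $Z$, and then by continuity for all $Z$ holomorphic in $U$. This relation is compatible with products of loops. For $\hat g=e^{\hat X}$ it follows by exponentiating $[\hat X,\hat Z]=\widehat{[X,Z]}+\oint(\partial X,Z)\,\frac{dy}{2\pi i}$.

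On a relatively compact subannulus of $U$, every $g$ is a finite product of exponentials. Indeed, the Birkhoff--Grothendieck theorem gives $g=g_-y^\lambda g_+$, with $g_+$ holomorphic for $|y|<R$ and $g_-$ holomorphic for $r<|y|\le\infty$. The paths $g_+(ty)$ and $g_-(y/t)$, $t\in[0,1]$, join $g_\pm$ to constants, and $G$ is connected. Subdividing, we write $g_\pm$ as products of loops close to $1$, which have holomorphic logarithms. The loop $y^\lambda$ is a product of loops $\exp(cy^jE_\alpha)$, since this is true of $\operatorname{diag}(y,y^{-1})$ in each root subgroup $SL_2$. We take $\hat g$ to be the corresponding product of operators $e^{\hat X}$, which is invertible.

\emph{Uniqueness.} Let $\tilde g$ be another bounded solution of \eqref{modes}, possibly on a smaller annulus. Then $\hat g^{-1}\tilde g$ commutes with all $\xi_{(p)}$. Each homogeneous component of $\hat g^{-1}\tilde g\vac$ is thus annihilated by the $\xi_{(p)}$ with $p\ge0$. Since $\sL$ is irreducible, this vector is a multiple of $\vac$, and $\hat g^{-1}\tilde g$ is a scalar. In particular, the operators constructed on an exhausting sequence of subannuli agree after rescaling. This proves existence and uniqueness on $U$, as well as (i).

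\emph{Meromorphic loops.} By the Cartan decomposition, a loop meromorphic at $0$ equals $g_1y^\lambda g_2$ near $0$, with $g_1$ and $g_2$ holomorphic. Each $g_i$ is a constant times $e^X$ with $X(0)=0$. For such $X$, and for $X=cy^jE_\alpha$, the operator $\hat X$ is locally nilpotent on $\sL$. So $\hat g$ preserves $\sL$, and exponentiating \eqref{comm} gives \eqref{Yconj}. If $g$ is holomorphic at $0$, this product is $\rho(g)$. The argument at infinity is the same, with $\sL'$ in place of $\sL$. This proves (ii).

Finally, \eqref{modes} with $g=y^\lambda$ and $Z=h\in\h$ reads $\hat g\,h_{(0)}=\bigl(h_{(0)}+(\lambda,h)\bigr)\hat g$. This is (iii). \qed

\end{document}
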